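\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, latexsym}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\ve{\varepsilon}
\def\tr{\operatorname{tr}}
\def\osc{\operatorname{osc}}
\def\mes{\operatorname{mes}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{note}[theorem]{Remark}

\begin{document}

\begin{center}
\textbf{ON WIENER NORM OF LARGE POWERS OF A UNIMODULAR FUNCTION}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
Abstract.
\end{center}

{\it \small
Let $\varphi$ be an absolutely continuous map of the circle to itself which is
not affine. We prove that the Wiener norm of $e^{2\pi in\varphi}$ is
$\gg\log|n|/(\log\log|n|)^6$ for every sufficiently large $|n|$, and not only
along a subsequence. This is best possible up to the power of $\log\log|n|$.
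The proof rests on a structure theorem for a single unimodular function on a
compact abelian group.}

\section{Introduction}

Let $G$ be a compact abelian group with Haar probability measure $\mes$.
If $u=\sum_\gamma\hat u(\gamma)\gamma$ is the expansion of a continuous
function in the characters of $G$, then its Wiener norm is
$$\|u\|_A=\sum_\gamma|\hat u(\gamma)|.$$
A function $u$ is called unimodular if $|u|=1$ everywhere; in this case
$\|u\|_A\ge1$. Put $\T=\R/\Z$, $e(t)=\exp(2\pi it)$ and
$\osc\theta=\max\theta-\min\theta$. A {\it circle map} is a continuous function
$\varphi:\R\to\R$ for which $\varphi(x+1)-\varphi(x)$ is an integer, the degree
of $\varphi$.

Beurling and Helson \cite{BH} proved that the norms $\|e(n\varphi)\|_A$,
$n\in\Z$, are bounded only if $\varphi$ is affine. For other piecewise linear
maps these norms have order $\log|n|$, see \cite{Kahane_book}. Kahane
\cite{Kahane} conjectured that every non--affine circle map satisfies
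\begin{equation}\label{kahane}
\limsup_{|n|\to\infty}\frac{\|e(n\varphi)\|_A}{\log|n|}>0.
\end{equation}
Lebedev \cite{Lebedev} obtained (\ref{kahane}) with
$(\log\log|n|/\log\log\log|n|)^{1/12}$ in the denominator, and Konyagin and
Shkredov \cite{KS_BH} with $(\log|n|)^{1/22+o(1)}$. A further quantitative
version is due to Sanders \cite{Sanders_BH}, and a proof of Kahane's conjecture
has recently been given by Ohrysko \cite{Ohrysko}.

A statement of the form (\ref{kahane}) produces {\it some} powers of large norm.
Here we ask for a lower bound for {\it every} large power. For non--affine maps
of class $C^2$ the norms have order $|n|^{1/2}$, see \cite{Kahane_book}. Already
in the class $C^1$ their growth can be arbitrarily close to logarithmic
\cite{Lebedev_C1}.

When only one power is known to have small norm, one has to understand an
individual unimodular function. The discrete model of this is the Littlewood
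problem modulo a prime $p$, which concerns the functions $2\chi_A-1$,
$A\subset\Z_p$. For $|A|\asymp p$, $|A|<p/2$, Green and Konyagin \cite{GK}
proved the lower bound $(\log p)^{1/3+o(1)}$ and Sanders \cite{Sanders} the
bound $(\log p)^{1/2+o(1)}$. Konyagin and Shkredov \cite{KS}, who came to the
problem from Lebedev's work, treated sets of medium size.

Our main result reaches the exponent $1$ for all large powers.

\begin{theorem}\label{main}
Let $\varphi$ be a circle map. Suppose that there is an interval on which
$\varphi$ has bounded variation and $\varphi'$ is not almost everywhere equal to
a constant. Then for all integers $n$ with $|n|\ge n_0(\varphi)$
$$\|e(n\varphi)\|_A\gg\frac{\log|n|}{(\log\log|n|)^6},$$
with an absolute implied constant. In particular, this holds for every
absolutely continuous circle map which is not affine.
\end{theorem}

Outside the interval nothing beyond continuity is assumed. There is also a
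uniform version, which involves no sequence of powers.

\begin{theorem}\label{uniform}
Let $0<\delta\le1$, $N\ge N_0(\delta)$, and let $\psi$ be an absolutely
continuous circle map of degree $d$ such that
$$\|\psi'\|_{L^2(\T)}\le N,\qquad \osc\,(\psi(x)-dx)\ge\delta N.$$
Then $\|e(\psi)\|_A\gg_\delta\log N/(\log\log N)^6$.
\end{theorem}

Both results follow from the next theorem. It says that a unimodular function
of norm $M$ can be averaged so that it stays almost unimodular at {\it every}
point and acquires a set of uniform almost periods of measure
$\exp(-M^{1+o(1)})$.

\begin{theorem}\label{structure}
Let $u$ be a unimodular function on $G$ with $\|u\|_A\le M$. Let $0<\ve\le1/2$,
and let $I\subset G$ have positive measure. Put
$$k=2\lceil\log_2(4M)\rceil,\qquad
K=\ve^{-2}M\log^5(2M/\ve)+\log(1/\mes I).$$
Then there are independent identically distributed random variables
$x_1,\dots,x_k$ with values in $I$, and a set $B\subset G$ with
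$\mes B\ge\exp(-O(K\log K))$, such that the function
$$g(y)=\E\,u(y+x_1+\dots+x_k)$$
satisfies
\begin{equation}\label{modulus}
1-\ve\le|g(y)|^2\le1\qquad(y\in G),
\end{equation}
\begin{equation}\label{periods}
|g(y+h)-g(y)|\le1/4\qquad(y\in G,\ h\in B).
\end{equation}
\end{theorem}

The proof in \cite{Sanders} passes through a chain of Bohr sets, and each step
has a cost in every dimension of the current Bohr set. We replace the chain by
one probability density which solves an extremal problem. The main step is
Lemma~\ref{key}. It plays the part of the bound for the dimension of the large
spectrum in terms of $\|f\|_A/\|f\|_\infty$ which is used in \cite{Sanders} and
goes back to Bourgain. The idea of extracting the linear term of a Riesz product
at a logarithmic cost is taken from that circle of results (see also
\cite{Mela}). The adaptive Riesz products of Lemma~\ref{martingale} are a
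discrete form of Eldan's stochastic localization \cite{Eldan}.

Two things are not achieved here. We do not remove the power of $\log\log|n|$.
Also, Theorem~\ref{main} does not cover singular maps, or maps of unbounded
variation on every interval; see Remark~\ref{singular}.

\section{Almost periods and the argument}

The connectedness of the circle enters only through the following lemma.

\begin{lemma}\label{argument}
Let $g$ be a continuous function on $\T$ with $|g|\ge1/2$, and let
(\ref{periods}) hold for a set $B\subset\T$ of positive measure. Write
$g(x)=|g(x)|e(lx+\theta(x))$, where $l\in\Z$ and $\theta:\T\to\R$ is continuous.
Then
$$\osc\theta\le1/\mes B.$$
\end{lemma}

{\bf Proof.} Fix $h\in B$. The values of $g(x+h)/g(x)$ lie in the disc
$|z-1|\le1/2$, on which $|\arg z|\le\pi/6$. Hence the continuous function
$\theta(x+h)-\theta(x)$ has oscillation at most $1/6$. Its mean is zero, so
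$$|\theta(x+h)-\theta(x)|\le1/6\qquad(x\in\T,\ h\in B).$$
For each integer $j$ with $0\le j\le\osc\theta$ choose $y_j$ with
$\theta(y_j)=\min\theta+j$. The sets $y_j+B$ are pairwise disjoint, and there are
more than $\osc\theta$ of them.
$\hfill\Box$

\section{Entropy, Chang's lemma, and extremal densities}

A {\it density} is a nonnegative function $\mu$ on $G$ with $\int\mu=1$. Put
$$D(\mu)=\int\mu\log\mu\ge0,\qquad \mu[\gamma]=\int\gamma\mu.$$
We need Chang's lemma \cite{Chang} in its known entropy form. The short proof is
included for completeness.

\begin{lemma}\label{chang}
If $D(\mu)<\infty$, then there is a set $\Lambda$ of at most $16D(\mu)$
characters such that every $\gamma$ with $|\mu[\gamma]|\ge1/2$ has the form
$\prod_{\chi\in\Lambda}\chi^{c_\chi}$ with $c_\chi\in\{0,\pm1\}$.
\end{lemma}

{\bf Proof.} Let $\Lambda$ be a finite subset of
$\{\gamma:|\mu[\gamma]|\ge1/2\}$ which is dissociated, that is, admits no
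nontrivial relation with exponents $0,\pm1$. Choose $|\omega_\chi|=1$ with
$\omega_\chi\mu[\chi]\ge1/2$ and put
$R=\prod_{\chi\in\Lambda}(1+\frac14\Re\omega_\chi\chi)$. Then $\int R=1$, and
Jensen's inequality gives $\int\mu\log R\le D(\mu)$. Since $\log(1+t)\ge t-t^2$
for $|t|\le1/4$, we also have $\int\mu\log R\ge|\Lambda|(1/8-1/16)$. Thus
$|\Lambda|\le16D(\mu)$, and a maximal such $\Lambda$ has the required property.
$\hfill\Box$

\bigskip

From now until the end of Section~\ref{sec_structure}, let $u,M,I$ be as in
Theorem~\ref{structure}. Let $H$ be the space of square summable complex
sequences indexed by the characters. We regard it as a {\it real} Hilbert space
with $\langle\xi,\eta\rangle=\Re\sum\xi_\gamma\overline{\eta_\gamma}$. The symbol
$\xi\otimes\eta$ denotes the operator $\zeta\mapsto\langle\zeta,\eta\rangle\xi$.
We write $\|\cdot\|$ and $\|\cdot\|_{HS}$ for the operator norm and the
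Hilbert--Schmidt norm. Define
$$a(x)=\left(|\hat u(\gamma)|^{1/2}\gamma(x)\right)_\gamma\in H,
\qquad |a(x)|^2\le M.$$
The mean and the covariance of $a$ with respect to a density $\mu$ are
$$a(\mu)=\int a\mu,\qquad
\Sigma(\mu)=\int(a-a(\mu))\otimes(a-a(\mu))\,\mu.$$
The operator $\Sigma(\mu)$ is positive and $\tr\Sigma(\mu)\le M$.

Fix $\lambda\ge2$. Among the densities vanishing outside $I$ choose one which
minimizes
\begin{equation}\label{functional}
D(\mu)-\lambda|a(\mu)|^2.
\end{equation}
A minimizer exists. Indeed, the sets $\{D\le C\}$ are convex, closed and
uniformly integrable, hence weakly compact in $L^1$, while
$|a(\mu)|^2=\sum|\hat u(\gamma)||\mu[\gamma]|^2$ is weakly continuous on
densities. Denote the minimizer by $\mu$ and put $\Sigma=\Sigma(\mu)$.
Comparison with the uniform density on $I$ gives
\begin{equation}\label{entropy}
D(\mu)\le\lambda M+\log(1/\mes I).
\end{equation}
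Let $\mu'$ be a random density with finitely many values and $\E\mu'=\mu$. Its
values vanish outside $I$. Comparing each of them with $\mu$ in
(\ref{functional}) and averaging, we obtain
\begin{equation}\label{stable}
\lambda\,\E|a(\mu')-a(\mu)|^2\le\E D(\mu')-D(\mu).
\end{equation}
We apply this to the following construction.

\begin{lemma}\label{martingale}
Let $\alpha>0$, and let $p_1,\dots,p_r\in H$ satisfy
$\langle\Sigma p_i,p_i\rangle=1$. For every sufficiently large integer $N$ there
are densities $\mu_\xi$, indexed by $\xi=(\xi_{ji})\in\{\pm1\}^{N\times r}$, and
operators $E_1,\dots,E_N$ such that
\begin{equation}\label{E_bounds}
0\le E_j\le\Sigma,\qquad \tr E_j\le\alpha^2r/\lambda,
\end{equation}
and, for uniformly distributed $\xi$,
\begin{equation}\label{walsh}
\E\,\xi_{ji}\,a(\mu_\xi)=\alpha N^{-1/2}(\Sigma-E_j)p_i.
\end{equation}
\end{lemma}

{\bf Proof.} Put $\mu_0=\mu$ and $\mu_j=\mu_{j-1}(1+w_j)$, where
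$$w_j(x)=\alpha N^{-1/2}\sum_{i=1}^r\xi_{ji}\langle a(x)-a(\mu_{j-1}),p_i\rangle.$$
For large $N$ we have $|w_j|\le2\alpha(M/N)^{1/2}\sum|p_i|\le1/2$. Also
$\int\mu_{j-1}w_j=0$. So the $\mu_j$ are densities, and they form a martingale.
Define $\mu_\xi=\mu_N$ and
$$E_j=\E\,(a(\mu_{j-1})-a(\mu))\otimes(a(\mu_{j-1})-a(\mu)).$$
From $\E\mu_{j-1}=\mu$ we get $\E\Sigma(\mu_{j-1})=\Sigma-E_j$. In particular
$0\le E_j\le\Sigma$. Further,
$$a(\mu_j)-a(\mu_{j-1})=\alpha N^{-1/2}\sum_{i=1}^r\xi_{ji}\Sigma(\mu_{j-1})p_i,$$
and $\mu_{j-1}$ depends only on the first $j-1$ rows of $\xi$. This gives
(\ref{walsh}).

Since $(1+w)\log(1+w)\le w+w^2$, we have
$$\E D(\mu_j)-\E D(\mu_{j-1})\le\E\int\mu_{j-1}w_j^2
=\frac{\alpha^2}N\sum_{i=1}^r\langle(\Sigma-E_j)p_i,p_i\rangle
\le\frac{\alpha^2r}N.$$
Hence $\E D(\mu_{j-1})-D(\mu)\le\alpha^2r$, and (\ref{stable}) yields the bound
for $\tr E_j$.
$\hfill\Box$

\section{Upper estimates of the interaction of two summands}

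Let $x,x'$ be independent, each with the extremal density $\mu$. We show that
for every $y$ the function $u(y+x+x')$ is close to the sum of a function of $x$
and a function of $x'$. The main statement of the section is the following.

\begin{lemma}\label{key}
Let $U$ be an operator on $H$ such that $\|U\|\le1$ and
$|\langle a(x),Ua(x')\rangle|\le1$ for all $x,x'\in G$. Then
$$\|\Sigma^{1/2}U\Sigma^{1/2}\|_{HS}^2\ll\lambda^{-1}\log^3(\lambda M).$$
\end{lemma}

We first record a fact about polynomials.

\begin{lemma}\label{bernstein}
Let $P(z)=\sum c_jz^j$ be a real polynomial with $\sum|c_j|\le M$ and $|P|\le1$
on $[-1,1]$. Then $|P'(0)|\le3\lceil\log_2(2M)\rceil$.
\end{lemma}

{\bf Proof.} Let $d=\lceil\log_2(2M)\rceil$. The polynomial
$\sum_{j\le d}c_jz^j$ is bounded on $[-1/2,1/2]$ by $1+M2^{-d}\le3/2$. By
Bernstein's inequality at the centre of this interval, $|c_1|\le2d\cdot3/2$.
$\hfill\Box$

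\bigskip

{\bf Proof of Lemma \ref{key}.} Put $T=\Sigma^{1/2}U\Sigma^{1/2}$ and
$L=\log(\lambda M)$. For an integer power $s$ of $2$, let $H_s$ be the span of
the eigenvectors of $\Sigma$ with eigenvalues in $(s,2s]$, and let $\Pi_s$ be the
orthogonal projection onto $H_s$. Take the power $s_0$ with
$s_0\le(\lambda M)^{-1}<2s_0$ and put $\Pi=\sum_{s\ge s_0}\Pi_s$. As
$\tr\Sigma\le M$, the rank of $\Pi$ is at most $2\lambda M^2$, and only $O(L)$
consecutive powers $s$ occur in this sum. Moreover,
$$\|(1-\Pi)T\|_{HS}^2\le s_0\|U\Sigma^{1/2}\|_{HS}^2\le s_0M\le1/\lambda,$$
and the same bound holds for $T(1-\Pi)$. Now write
$$\Pi T\Pi=\sum_\rho T_\rho,\qquad
T_\rho=\sum_{s:\ s,\,s/\rho\ge s_0}\Pi_sT\Pi_{s/\rho},$$
where $\rho$ runs over $O(L)$ powers of $2$. The operators $T_\rho$ are mutually
orthogonal in the Hilbert--Schmidt sense. It is enough to prove that the
singular values $\sigma_1\ge\sigma_2\ge\dots$ of each $T_\rho$ satisfy
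\begin{equation}\label{singular_values}
\sigma_r^2\ll\frac L{\lambda r}.
\end{equation}
Indeed, summation over $r\le2\lambda M^2$ and then over $\rho$ gives the lemma.

Fix $\rho$ and $r$ with $\sigma_r>0$. The blocks of $T_\rho$ have orthogonal
domains and orthogonal ranges. Hence there are orthonormal systems
$e_1,\dots,e_r$ and $e'_1,\dots,e'_r$ such that
$$\langle e_i,Te'_i\rangle=\sigma_i,\qquad e_i\in H_{s_i},\qquad
e'_i\in H_{s_i/\rho}$$
for suitable $s_i$. Below, $\Sigma^{-1/2}$ is taken on the range of $\Pi$ and is
zero on its orthogonal complement. Put
$$p_i=\Sigma^{-1/2}e_i,\qquad q_i=\Sigma^{-1/2}e'_i,\qquad
W=\sum_{i=1}^re'_i\otimes e_i,\qquad Z=\sum_{i=1}^rq_i\otimes p_i.$$
Then $Z=\Sigma^{-1/2}W\Sigma^{-1/2}$. The partial isometry $W$ maps $H_s$ into
$H_{s/\rho}$, and therefore
\begin{equation}\label{Z_bounds}
\|\Sigma Z\|\le\sqrt{2/\rho},\qquad\|Z\Sigma\|\le\sqrt{2\rho},\qquad
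\|\Sigma^{1/2}Z\Sigma^{1/2}\|\le1.
\end{equation}
Set
$$t=\lambda\sigma_r/8,\qquad \alpha^2=t\sqrt\rho,\qquad \beta^2=t/\sqrt\rho.$$
Apply Lemma~\ref{martingale} to $\alpha,(p_i)$ and to $\beta,(q_i)$ with the
same $N$. Denote the resulting densities by $\mu_\xi,\mu'_\xi$ and the operators
by $E_j,E'_j$.

For $z\in[-1,1]$ let $(\xi_{ji},\xi'_{ji})$ be independent pairs of uniform signs
with $\E\xi_{ji}\xi'_{ji}=z$, and define
$$P(z)=\E\,\langle a(\mu_\xi),Ua(\mu'_{\xi'})\rangle.$$
This is an average of numbers $\langle a(x),Ua(x')\rangle$, so $|P(z)|\le1$.
Take the Walsh expansions $a(\mu_\xi)=\sum_SA_S\xi^S$ and
$a(\mu'_\xi)=\sum_SA'_S\xi^S$, with coefficients in $H$. Then
$$P(z)=\sum_Sz^{|S|}\langle A_S,UA'_S\rangle,$$
and $\sum_S|A_S||A'_S|\le M$ by Parseval's identity and the Cauchy--Schwarz
inequality. Lemma~\ref{bernstein} gives
\begin{equation}\label{upper}
|P'(0)|\ll L.
\end{equation}

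On the other hand, by (\ref{walsh}) and $\alpha\beta=t$,
$$P'(0)=\frac tN\sum_{j=1}^N\tr\left((\Sigma-E_j)U(\Sigma-E'_j)Z\right).$$
Expand the product. The principal term is
$$\tr(\Sigma U\Sigma Z)=\sum_{i=1}^r\langle e_i,Te'_i\rangle\ge r\sigma_r.$$
For the two mixed terms, (\ref{E_bounds}) and (\ref{Z_bounds}) give
$$|\tr(E_jU\Sigma Z)|\le\|\Sigma Z\|\tr E_j\le\sqrt2\,tr/\lambda,$$
$$|\tr(\Sigma UE'_jZ)|\le\|Z\Sigma\|\tr E'_j\le\sqrt2\,tr/\lambda.$$
Since $E_j,E'_j\le\Sigma$, the last inequality in (\ref{Z_bounds}) implies
$\|(E'_j)^{1/2}ZE_j^{1/2}\|\le1$. The trace norm of $E_j^{1/2}U(E'_j)^{1/2}$ is
at most $(\tr E_j\cdot\tr E'_j)^{1/2}$. Thus
$$|\tr(E_jUE'_jZ)|\le(\tr E_j\cdot\tr E'_j)^{1/2}\le tr/\lambda.$$
Altogether
$$P'(0)\ge t\left(r\sigma_r-\frac{4tr}\lambda\right)=\frac{\lambda r\sigma_r^2}{16}.$$
Together with (\ref{upper}) this proves (\ref{singular_values}).
$\hfill\Box$

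\bigskip

Let $\E_x,\E_{x'}$ denote averaging in the indicated variable.

\begin{lemma}\label{interaction}
For every $y\in G$
$$\E\left|(1-\E_x)(1-\E_{x'})\,u(y+x+x')\right|^2\ll\lambda^{-1}\log^3(\lambda M).$$
\end{lemma}

{\bf Proof.} Write $\hat u(\gamma)=\tau_\gamma|\hat u(\gamma)|$ with
$|\tau_\gamma|=1$. For $\omega\in\{1,i\}$ the formula
$(U\eta)_\gamma=\overline{\omega\tau_\gamma\gamma(y)\eta_\gamma}$ defines a real
linear isometry of $H$, and
$$\langle a(x),Ua(x')\rangle=\Re\,\omega u(y+x+x').$$
Thus Lemma~\ref{key} applies to $U$. The operator $(1-\E_x)(1-\E_{x'})$ turns the
left side into $\langle a(x)-a(\mu),U(a(x')-a(\mu))\rangle$. The mean square of
this expression is $\|\Sigma^{1/2}U\Sigma^{1/2}\|_{HS}^2$. It remains to add the
estimates for the two values of $\omega$.
$\hfill\Box$

\section{Proof of Theorem~\ref{structure}}\label{sec_structure}

Put $m=k/2$ and $\lambda=C\ve^{-2}\log^5(2M/\ve)$. If the absolute constant $C$
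is large, then the left side in Lemma~\ref{interaction} is at most
$(\ve/7m)^2$ for all $y$. By (\ref{entropy}) we have $D(\mu)\ll K$. Let
$x_1,\dots,x_k$ be independent, each with density $\mu$.

We begin with (\ref{modulus}). The argument is a simple instance of the method
of Friedgut, Kalai and Naor \cite{FKN}. Fix $y$ and put
$F=u(y+x_1+\dots+x_k)$. Let $Q_1$ be averaging in $x_1,\dots,x_m$, and let $Q_2$
be averaging in the other $m$ variables. The operators $\E_{x_i}$ are commuting
orthogonal projections, so
$$(1-Q_1)(1-Q_2)\le\sum_{i\le m<j}(1-\E_{x_i})(1-\E_{x_j}).$$
Lemma~\ref{interaction} holds for all translations, so it can be applied to each
pair $x_i,x_j$ with the remaining variables fixed. For $R=(1-Q_1)(1-Q_2)F$ this
gives
$$\|R\|_2\le\ve/7.$$
The random variables $X=Q_2F-g(y)$ and $Y=Q_1F-g(y)$ are independent,
identically distributed and of mean zero. Put $v=\E|X|^2$. We have
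$$F-R=g(y)+X+Y=Q_1F+Q_2F-g(y).$$
Hence $|F-R|\le3$, and from $|F|=1$ we get
$\left||F-R|^2-1\right|\le4|R|$. At the same time
$$(1-Q_1)(1-Q_2)\left(|F-R|^2-1\right)=2\Re X\overline Y,$$
and
$$\E(2\Re X\overline Y)^2=2v^2+2|\E X^2|^2\ge2v^2.$$
Therefore $\sqrt2\,v\le4\|R\|_2$. The four terms in $F=g(y)+X+Y+R$ are
orthogonal, so
$$0\le1-|g(y)|^2=2v+\|R\|_2^2\le7\|R\|_2\le\ve.$$

To prove (\ref{periods}), take $\Lambda$ from Lemma~\ref{chang}, put
$d=|\Lambda|+1\ll K$, and define
$$B=\{h\in G:\ |\chi(h)-1|\le(8Md)^{-1}\text{ for all }\chi\in\Lambda\}.$$
By the pigeonhole principle,
$\mes B\ge\lceil16\pi Md\rceil^{-d}\ge\exp(-O(K\log K))$. If $h\in B$ and
$|\mu[\gamma]|\ge1/2$, then $|\gamma(h)-1|\le1/(8M)$. Since
$\hat g(\gamma)=\hat u(\gamma)\mu[\gamma]^k$, we obtain
$$|g(y+h)-g(y)|\le\sum_\gamma|\hat u(\gamma)||\mu[\gamma]|^k|\gamma(h)-1|
\le\frac18+2M2^{-k}\le\frac14.$$
The theorem is proved.
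$\hfill\Box$

\section{Proofs of Theorems~\ref{main} and \ref{uniform}}

{\bf Proof of Theorem \ref{main}.} By the Lebesgue differentiation theorem, for
almost every $y$ in the given interval the variation of
$x\mapsto\varphi(x)-\varphi'(y)x$ on $[y,y+\delta]$ is $o(\delta)$ as
$\delta\to0$. Choose two such points $y_1,y_2$ at which the numbers
$c_j=\varphi'(y_j)$ are distinct, and put $\kappa=|c_1-c_2|/8$. Fix
$0<\delta<1$ so that for $j=1,2$ the variation of $\varphi(x)-c_jx$ on
$[y_j,y_j+2\delta]$ is at most $\kappa\delta$. These choices depend only on
$\varphi$.

Let $u=e(n\varphi)$ and $M=\|u\|_A$, which we may assume finite. Apply
Theorem~\ref{structure} with $\ve=1/2$ and $I=[0,\delta/k]$. Then
$S=x_1+\dots+x_k\in[0,\delta]$ and
\begin{equation}\label{K_bound}
K\ll M\log^5(4M)+\log(1/\delta).
\end{equation}
We have $|g|\ge1/2$. Write $g(x)=|g(x)|e(lx+\theta(x))$ as in
Lemma~\ref{argument}. That lemma gives
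\begin{equation}\label{theta_upper}
\osc\theta\le\exp(O(K\log K)).
\end{equation}

We now estimate $\osc\theta$ from below. The function
$$g(x)e(-nc_jx)=\E\,e\left(n(\varphi(x+S)-c_jx)\right)$$
has variation at most $2\pi|n|\kappa\delta$ on $[y_j,y_j+\delta]$, and its
modulus is at least $1/2$. Its argument therefore changes by at most
$4\pi|n|\kappa\delta$ over this interval. Consequently
$$|l-nc_j|\,\delta\le2|n|\kappa\delta+\osc\theta\qquad(j=1,2).$$
Adding these inequalities, we get
$8|n|\kappa\delta\le4|n|\kappa\delta+2\osc\theta$, that is,
$\osc\theta\ge2\kappa\delta|n|$.

By (\ref{theta_upper}) we have $K\log K\gg\log|n|$ for large $|n|$, and hence
$K\gg\log|n|/\log\log|n|$. In view of (\ref{K_bound}), for
$|n|\ge n_0(\varphi)$ this gives $M\gg\log|n|/(\log\log|n|)^6$.
$\hfill\Box$

\bigskip

{\bf Proof of Theorem \ref{uniform}.} Let $u=e(\psi)$ and assume that
$M=\|u\|_A$ is finite. Apply Theorem~\ref{structure} with $I=\T$ and
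$\ve=(\delta/16)^2$. For $S=x_1+\dots+x_k$, inequality (\ref{modulus}) gives
$$\E\|u(\cdot+S)-g\|_2^2=\int(1-|g|^2)\le\ve.$$
After translating $g$ we may therefore assume that $\|u-g\|_2\le\sqrt\ve$. Also
$\|g'\|_2\le\|u'\|_2\le2\pi N$.

Write $g=|g|e(\Theta)$ with $\Theta(x)=lx+\theta(x)$. We have
$2\pi\psi'=\Im\bar uu'$ and $2\pi\Theta'=|g|^{-2}\Im\bar gg'$. By
(\ref{modulus}),
$$|2\pi\Theta'-\Im\bar gg'|\le2\ve|g'|.$$
If $0\le b-a\le1$, then integration by parts gives
$$\int_a^b(\bar gg'-\bar uu')=\int_a^b(\bar g-\bar u)g'-\int_a^b\bar u'(g-u)
+\Big[\bar u(g-u)\Big]_a^b,$$
and this is at most $4\pi N\sqrt\ve+4$ in modulus. So the increments of $\Theta$
and $\psi$ over $[a,b]$ differ by at most $4N\sqrt\ve+1$. Taking $b=a+1$ we
obtain the same bound for $|l-d|$. It follows that
$$\delta N\le\osc\,(\psi(x)-dx)\le\osc\theta+8N\sqrt\ve+2,$$
whence $\osc\theta\ge\delta N/2-2$. Inequality (\ref{theta_upper}) holds as
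before, now with $K\ll_\delta M\log^5(4M)$, and the result follows.
$\hfill\Box$

\begin{note}
Theorem~\ref{structure} applies to the discrete problem of
\cite{GK,Sanders,KS} as well. Let $A\subset\Z_p$ and
$\delta p\le|A|\le p/2$. Take $u=2\chi_A-1$, $I=\Z_p$ and $\ve=\delta$. Then $g$
is real, $|g|\ge1-\delta$, and the mean of $g$ has modulus at most $1-2\delta$.
So $g$ takes both signs. By (\ref{periods}) the sign of $g$ is invariant under
$B$, which forces $B=\{0\}$. Hence for large $p$
$$\|\chi_A\|_A\gg_\delta\log p/(\log\log p)^6.$$
\end{note}

\begin{note}\label{singular}
The bound (\ref{theta_upper}) needs no regularity of $u$. Regularity is used
only to show that the average $g$ winds in the same way as $u$. For a singular
map, such as the Cantor function, all the winding of $e(n\varphi)$ can take
place on a set too small to affect $g$. The present method then gives no
estimate.
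\end{note}

\end{document}
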